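\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title[The conjectured exponent for thin sets of type II]{The conjectured exponent for integral points in thin sets of type II: determinants, differencing, and stratification}
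\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(Y,X_1,\ldots,X_n)$ be an absolutely irreducible integer polynomial of degree $d\ge2$ in $Y$, and let $N(F,B)$ be the number of integer points $x\in[-B,B]^n$ at which $F(Y,x)$ has a rational root. Suppose that the cover of $\A^n$ defined by $F$ is not pulled back by a linear map from a space of smaller dimension. We prove that $N(F,B)\ll_{F,\ep}B^{n-1+\ep}$ if $d\ge4$ and $n\ge2$, and also if $d\in\{2,3\}$ and $n\ge36$. The exponent $n-1$ is best possible. Up to the factor $B^\ep$, this answers a question of Bonolis, Pierce and Woo, the affine analogue of Serre's conjecture on thin sets, for all but finitely many pairs $(n,d)$. Nothing is assumed about the singularities, the total degree or the leading part of $F$.
\end{abstract}
\maketitle

\section{Introduction}

Given $F(Y,\bX)\in\Z[Y,X_1,\ldots,X_n]$ of degree $d\ge2$ in $Y$, we study
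\[N(F,B)=\#\{x\in\Z^n\cap[-B,B]^n: F(y,x)=0\text{ for some }y\in\Q\}.\]
For absolutely irreducible $F$, the large sieve gives $N(F,B)\ll_F B^{n-1/2}\log B$, by work of Cohen \cite{Coh} and Serre \cite[Ch.~13]{Ser}. The polynomial $Y^2-X_1$ attains this exponent, but it involves only one of the variables $X_i$. Motivated by a conjecture of Serre, Bonolis, Pierce and Woo \cite{BPW} asked whether suitably nondegenerate polynomials satisfy
\begin{equation}\label{conj}
N(F,B)\ll_F B^{n-1}(\log B)^c.
\end{equation}
We obtain the exponent $n-1$ under their nondegeneracy condition, apart from finitely many pairs $(n,d)$. The cyclic case illustrates the result.

\begin{thm}\label{cyclic}
Let $f\in\Z[X_1,\ldots,X_n]$ be a squarefree polynomial that cannot be written as a polynomial in fewer than $n$ linear forms. Suppose that $d\ge4$ and $n\ge2$, or that $d\ge2$ and $n\ge36$. Then $f(x)$ is a $d$-th power for only $O_{f,d,\ep}(B^{n-1+\ep})$ integer points $x\in[-B,B]^n$.
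\end{thm}

\subsection{The general results}
Put $\cL_F=\Q(\bX)[Y]/(F)$. The \textbf{rank} $\rho(F)$ is the least $r$ such that $\cL_F$ is generated over $\Q(\bX)$ by an element algebraic over $\Q(\ell_1,\ldots,\ell_r)$, for some rational linear forms $\ell_i(\bX)$. A polynomial monic in $Y$ is $(1,n)$-allowable in the sense of \cite{BPW} exactly when $\rho(F)=n$. Rank one must be excluded, since $N(Y^d-X_1,B)\gg B^{n-1+1/d}$.

\begin{thm}\label{main}
Let $F\in\Z[Y,X_1,\ldots,X_n]$ be absolutely irreducible, of degree $d\ge2$ in $Y$. Suppose that $d\ge4$ and $\rho(F)\ge2$, or that $\rho(F)\ge36$. Then for all $B\ge1$ and $\ep>0$,
\[N(F,B)\ll_{F,\ep}B^{n-1+\ep}.\]
\end{thm}

This combines two theorems with different proofs. The first is uniform up to a small power of $\|F\|$, the largest modulus of a coefficient of $F$. This uniformity is used to prove the second, which is the main part of the paper.

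\begin{thm}\label{high}
If $F$ is absolutely irreducible, $d\ge4$ and $\rho(F)\ge2$, then
\[N(F,B)\ll_{n,\deg F,\ep}\|F\|^\ep B^{n-1+\ep}.\]
\end{thm}

\begin{thm}\label{low}
Let $F$ be absolutely irreducible, with $d\in\{2,3\}$ and $\rho=\rho(F)$. If $\rho\ge36$ then $N(F,B)\ll_{F,\ep}B^{n-1+\ep}$. If $2\le\rho\le35$ then $N(F,B)\ll_{F,\ep}B^{n-1+1/(\rho+1)+\ep}$.
\end{thm}

All these results are unconditional. We do not reach the exponent $n-1$ for double and triple covers of rank at most $35$, and we do not replace $B^\ep$ by a power of $\log B$.

\subsection{Relation to earlier work on Serre's conjecture}
A full account is in the survey \cite{survey}.

\subsubsection{Projective setting}
Serre \cite[p.~178]{Ser} asked whether every thin subset of $\PP^{n-1}(\Q)$ has $O(B^{n-1}(\log B)^c)$ points of height at most $B$. For type II this amounts to \eqref{conj} for weighted homogeneous $F$. Broberg \cite{Bro} treated covers of $\PP^1$ and $\PP^2$. Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} settled all covers of degree $d\ge4$.

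\subsubsection{Affine setting}
The bound \eqref{conj} is proved in \cite{BCSSV} for $d\ge4$ when $F$ is monic and its top part, for weights $(e,1,\ldots,1)$ with $e$ an integer, contains $Y^d$ and is absolutely irreducible. For $d=2,3$ the same hypothesis gives the exponent $n-2+2/\sqrt d$. Theorem \ref{high} replaces this hypothesis by $\rho(F)\ge2$, in analogy with Vermeulen's theorem \cite{Ver} for type I.

For $d=2,3$, Heath-Brown and Pierce \cite{HBP} reached the exponent $n-1$ for $F=Y^d-f(\bX)$ when $n\ge10$ and $f$ has nonsingular leading form. With arbitrary singularities, the best exponent in high dimension was $n-1+1/(n+1)+\ep$. It is proved in \cite{BPW} for $(1,n)$-allowable $F$, under GRH unless $F$ is a polynomial in $Y^m$ with $m\ge2$. Bonolis, Santens and Woo \cite{BSW} obtained it without GRH under a condition on the Galois closure.

\subsection{Determinants, differencing, and stratification}
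Theorem \ref{high} uses Heath-Brown's determinant method \cite{HB02} with Salberger's device of comparing neighbouring moduli \cite{Sal}. As in \cite{BCSSV}, one is left with lines over which the cover has a section. We count these in the dual plane, using no information at infinity.

For Theorem \ref{low} we use the polynomial sieve, which descends from the square sieve \cite{HB84}. Saving a factor $B$ requires cancellation in sums of length $B$ to moduli of size $B^2$, where Poisson summation saves nothing. Like Heath-Brown and Pierce, we factor the modulus and apply the $q$-analogue of van der Corput differencing. For singular $F$ the resulting complete sums can be large on big subvarieties, and we need three further ideas.

First, we modify the sieve weight. Deleting its Fourier coefficients on strata of small mass hardly changes its values. Afterwards the Fourier transform is either uniformly small, or supported on nonlinear cones, and the second case is handled by dimension growth.

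Second, we keep the average over one large prime inside the Cauchy--Schwarz inequality, as is done in the dispersion method. Only the two largest sizes of the differenced sums then remain troublesome.

Third, we prove an inverse theorem: the strata on which those sizes occur contain few integral points, unless the cover is pulled back from a line by a quadratic polynomial. Such covers are easy to treat directly.

\subsection{Organization}
Section \ref{prelim} gathers counting results and interprets the rank geometrically. Theorem \ref{high} is proved in \S\ref{det}. In \S\ref{strat} we set up a stratification with matching upper and lower bounds, and in \S\ref{large} we prove the inverse theorem (Proposition \ref{inverse}). The sieve is applied in \S\ref{sieve}, and \S\ref{combine} finishes the proof of Theorem \ref{low}. Examples, including the deduction of Theorem \ref{cyclic}, are in \S\ref{examples}.

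\section{Preliminaries}\label{prelim}

We write $|x|$ for the maximum norm and $\E$ for an average. A \emph{cone} is a locally closed subset of affine space that is stable under nonzero scalars.

\subsection{Counting results}
\begin{lem}\label{count}
Consider integer points $x\in\Z^N$ with $|x|\le H$, where $H\ge1$.
\begin{enumerate}[(i)]
\item A variety of dimension $m$ and bounded degree, in characteristic $0$ or $p>2H$, contains $O(H^m)$ of them.
\item \cite[Thm.~0.1]{Sal} A closed $\Q$-irreducible cone $V$ of dimension $m$ that is not a linear space contains $O_{V,\ep}(H^{m-1+\ep})$ of them.
\item \cite[Thm.~3.3]{Bha} If $V$ is a variety of dimension $m$ over $\Q$, with a fixed integral model, then $O_{V,\ep}(H^{m+1+N\ep})$ of them reduce into $V(\F_p)$ for some prime $p>H^{1-\ep}$.
\item \cite[Ch.~13]{Ser} A fixed thin set contains $O_\ep(H^{N-1/2+\ep})$ of them.
\item \cite{BP} An absolutely irreducible plane curve of degree $\delta$ contains $O_{\delta,\ep}(H^{1/\delta+\ep})$ of them.
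\end{enumerate}
\end{lem}

The next lemma goes back to Linnik.

\begin{lem}\label{linnik}
Fix $C,\eta>0$, and let $\cP$ consist of $\gg R/\log R$ primes in $[R,2R]$, where $R=B^\eta$. Then only $O(B^\ep)$ squarefree integers $m$ with $|m|\le B^C$ satisfy $|\E_{p\in\cP}(\frac mp)|\ge1/2$.
\end{lem}
\begin{proof}
Fix $k$ with $R^k\ge B^{2C}$. The large sieve for primitive characters, applied to $(\sum_{p\in\cP}\chi(p))^k$, bounds the number of such $m$ by $O(R^k|\cP|^{k}/|\cP|^{2k})=O((\log B)^k)$.
\end{proof}

\subsection{The branch divisor}
Let $F$ be absolutely irreducible with $d\ge2$. Let $D\subset\A^n$ be the branch locus of the normalization of $\A^n$ in $\cL_F$. It is a nonempty hypersurface defined over $\Q$, by purity and the simple connectedness of affine space. Components of $D$ are taken over $\overline\Q$. The group $\Stab(D')$ of translations preserving a hypersurface $D'$ is a linear subspace.

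\begin{lem}\label{branch}
\begin{enumerate}[(i)]
\item Let $\phi:\A^n\to\A^m$ be a dominant morphism over $\overline\Q$ with irreducible geometric generic fibre. If $F$ has a root in the function field of that fibre, then no component of $D$ dominates $\A^m$.
\item We have $\rho(F)=n-\dim\Stab(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), $\cL_F$ embeds in the compositum of $\overline\Q(\bX)$ with a finite extension of $\overline\Q(\phi)$. This compositum is unramified along every divisor dominating $\A^m$. Taking $\phi$ linear gives $\dim\Stab(D)\ge n-\rho(F)$. Conversely, if $\dim\Stab(D)=k$, then $\A^n\setminus D=U\times\A^k$ in rational coordinates. In characteristic zero every finite \'etale cover of $U\times\A^k$ is pulled back from $U$, so $\rho(F)\le n-k$.
\end{proof}

If $a(\bX)$ is the leading coefficient of $F$ in $Y$, then $a^{d-1}F(Y/a,\bX)$ is monic and defines the same field. Its counting function differs by $O(B^{n-1})$. We therefore assume from now on that $F$ is monic in $Y$, and write $\Delta(\bX)$ for its discriminant.

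More generally, two polynomials defining the same extension have rational roots at the same points $x$, outside a hypersurface. After a change of variables in $\mathrm{GL}_n(\Z)$, the extension $\cL_F$ is defined by a polynomial in $Y,X_1,\ldots,X_\rho$. So it suffices to prove Theorem \ref{low} when $\rho(F)=n$.

\section{Covers of degree at least four}\label{det}

In this section implied constants depend only on $\ep$, $n$ and degrees. We often use the fact that a nonzero integer of size $\Lambda^{O(1)}$ has $O(1)$ prime factors exceeding a fixed positive power of $\Lambda$.

\begin{lem}[{\cite[\S3]{HB02}}]\label{padic}
Let $\phi_1,\ldots,\phi_M$ be power series over $\Z_p$ in $j$ variables, and let $z_1,\ldots,z_M\in(p\Z_p)^j$. The valuation of $\det(\phi_a(z_b))$ is at least the sum of the $M$ smallest degrees of monomials in $j$ variables. This sum is $M(M-1)/2$ if $j=1$, and $(2\sqrt2/3+o(1))M^{3/2}$ if $j=2$.
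\end{lem}

We first record a uniform form of the known bound for thin subsets of $\PP^1$.

\begin{lem}\label{line}
Suppose $f\in\Z[Y,T]$ has no root in $\Q(T)$. Then $f(Y,t)$ has a rational root for $O(A(A\|f\|)^\ep)$ rationals $t$ of height at most $A$.
\end{lem}
\begin{proof}
We may take $f$ irreducible and monic, with $\deg_Yf\ge2$ and total degree $\delta$. Put $\Lambda=A\|f\|$, and discard the zeros of the discriminant. For each remaining $t=t_1/t_2$, one of $O(1)$ fixed primes $p\asymp A\Lambda^\ep$ divides neither $t_2$ nor the discriminant at $t$. Fix $p$ and one of the $O(p)$ classes of the solution $(y,t)$ modulo $p$.

By Hensel's lemma the solutions in this class have a one-variable parametrization as in Lemma \ref{padic}. The $M=2k+2-\delta$ quantities $t_2^kt^i$ $(0\le i\le k)$ and $t_2^kyt^i$ $(0\le i\le k-\delta)$ are integers of size $A^k\Lambda^{O(1)}$. Their determinant at any $M$ solutions is divisible by $p^{M(M-1)/2}$, so it vanishes if $k$ and $\Lambda$ are large. Thus the whole class satisfies a nontrivial relation $a(t)+yb(t)=0$ of bounded degree, and has $O(1)$ elements by B\'ezout's theorem.
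\end{proof}

\subsection{Split lines}
Let $n=2$. A line is \emph{geometrically split} if $F$ has a root in its function field over $\overline\Q$. It is \emph{split} if the line and the root are defined over $\Q$. Such a root is a polynomial of degree at most $\deg F$. Hence the geometrically split lines form a constructible set of bounded complexity in the dual plane.

Call $F$ \emph{good} if it is absolutely irreducible and has only finitely many geometrically split lines in each direction. By Lemma \ref{branch}(i), an absolutely irreducible $F$ is good unless $D$ is a union of parallel lines. Put $\Lambda=B\|F\|$, which we may assume to be large.

\begin{lem}\label{split}
Let $F$ be good and $1\le A\le B$. There are $O(A\Lambda^\ep)$ split lines $u_1x_1+u_2x_2=u_0$, with $u=(u_1,u_2)$ primitive and $|u|\le A$, that contain an integer point $|x|\le B$.
\end{lem}
\begin{proof}
Here $u_0$ is an integer of size $O(B^2)$. Apart from $O(1)$ exceptions, the lines lie on $O(1)$ absolutely irreducible curves $\Phi(u_0,u_1,u_2)=0$ of bounded degree. None of these is a pencil of parallel lines, so $\deg_{u_0}\Phi\ge1$. A curve containing more than $(\deg\Phi)^2$ of our lines is defined by an integer form with $\|\Phi\|\ll B^{O(1)}$, by \cite[Thm.~4]{HB02}. There are three cases.

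If $\deg_{u_0}\Phi\ge2$, apply Lemma \ref{line} to $\Phi(Y,1,T)$.

Suppose that $\Phi=u_0a(u)-b(u)$ with $\deg a\ge1$. Then $a(u)\mid b(u)$, so $a(u)$ divides the nonzero resultant of the forms $a$ and $b$. This leaves $O(B^\ep)$ values for $a(u)$, and each is taken by $O(A)$ vectors $u$.

Otherwise the curve is the pencil through an affine rational point $(b_1,b_2)$ of height $B^{O(1)}$. Choose an integer $c\ne b_1$ with $c\ll1$ such that the line $x_1=c$ is not geometrically split. Then $F(Y,c,b_2+(c-b_1)T)$ has no root in $\Q(T)$. It has a rational root whenever $T$ is the slope of a split line of the pencil, so Lemma \ref{line} applies again.
\end{proof}

\subsection{Surfaces}
\begin{prop}\label{surface}
If $n=2$, $d\ge4$ and $F$ is good, then $N(F,B)\ll B\Lambda^\ep$.
\end{prop}
\begin{proof}
Discard the $O(B)$ points with $\Delta(x)=0$. For each remaining point fix an integer root $y$, so that $|y|\le\Lambda^{O(1)}$. Put $R=B^{1/2}\Lambda^\ep$ and $t=\lceil1/\ep\rceil$, and take a sufficiently large but bounded set of primes in $[R^{1/t},2R^{1/t}]$. A product $q$ of $t$ distinct such primes is \emph{admissible} for $x$ if it is coprime to $\Delta(x)$. For each $q$, the corresponding pairs $(y,x)$ fall into $O(q^2)$ classes modulo $q$.

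\emph{Auxiliary curves.} Fix one class. Consider the $M\sim2k^2$ monomials $y^ax_1^ix_2^j$ with $a\le3$ and $i+j\le k$. Their determinant at $M$ points of the class is at most $M!\,\Lambda^{O(M)}B^{2kM/3}$. By Hensel's lemma and Lemma \ref{padic}, it is divisible by $q^{(4/3+o(1))kM}$ as $k\to\infty$. It therefore vanishes for a suitable $k\ll1$. By Cramer's rule, the class satisfies a nontrivial relation $G(y,x)=0$ with $\deg_YG\le3<d$ and $\|G\|\le\Lambda^{O(1)}$. The resultant of $F$ and $G$ in $Y$ is nonzero. Hence $x$ lies on a plane curve $C_q$ of bounded degree and height $\Lambda^{O(1)}$, which depends only on the class.

\emph{Comparing moduli.} Discard $x$ if it is a singular point of the reduced curve $C_q\cup C_{q'}$ for some admissible $q,q'$ with $t-1$ common factors. That curve depends only on a class modulo $\mathrm{lcm}(q,q')$, so we discard $O(R^{2+2/t})$ points. Any two admissible moduli are joined by a chain of such neighbours. Thus each remaining $x$ is a smooth point of one absolutely irreducible curve $C$ that is a component of $C_q$ for every admissible $q$. Being the only component through $x$, it is defined over $\Q$, by an integer polynomial $g$ with $\|g\|\le\Lambda^{O(1)}$.

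Choose an admissible $q$ coprime to a nonzero partial derivative of $g$ at $x$. Label $x$ by $q$, its class modulo $q$, and $C$. There are $O(R^2)$ labels. For every $p\mid q$, the points $(y,x)$ with a given label have a one-variable $p$-adic parametrization.

\emph{Points with a given label.} If $\deg C\ge2$, choose two monomials in $x$ of each degree $1,\ldots,k$ that are not divisible by the leading monomial of $g$, for a graded order. If $C$ is a line that is not split, and $x_1$, say, is nonconstant on it, choose $x_1^i$ and $yx_1^i$ for $0\le i<k$. In both cases a $2k\times2k$ determinant is $O_k(\Lambda^{O(k)}B^{k^2})$ and is divisible by $q^{k(2k-1)}$. It vanishes for large $k$. The resulting relation does not hold identically on any component of the curve above $C$, so $O(1)$ points carry the label.

There remain $O(R^2)$ split lines. A line with primitive normal $u$ contains $O(1+B/|u|)$ of our points. By Lemma \ref{split} and dyadic summation, these lines contribute $O(R^2+B\Lambda^{2\ep})$. Renaming $\ep$ completes the proof.
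\end{proof}

\subsection{Deduction of Theorem \ref{high}}
Consider the restriction $F(Y,x_0+T_1v_1+T_2v_2)$. For generic $(x_0,v_1,v_2)$ it is absolutely irreducible by Bertini's theorem, and it is branched along the corresponding plane section of $D$. Since $\rho(F)\ge2$, the divisor $D$ is not a union of parallel hyperplanes. So this section is not a union of parallel lines, and the generic restriction is good.

Being good is a constructible condition of bounded complexity on the coefficients. Hence there is a nonzero polynomial $G(x_0,v_1,v_2)$ of bounded degree outside whose zeros the restriction is good. Fix bounded integer vectors $v_1,v_2$ with $G(\cdot,v_1,v_2)\not\equiv0$.

Each $x$ with $|x|\le B$ has $\gg B^2$ representations $x_0+t_1v_1+t_2v_2$ with $|x_0|\ll B$ and $|t_i|\le B$. Apply Proposition \ref{surface} to the good planes, and the trivial bound to the $O(B^{n-1})$ others. This gives $B^2N(F,B)\ll B^{n+1}(B\|F\|)^\ep$, as required. \qed

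\section{Counting functions and stratification}\label{strat}

From now on implied constants may depend on $F$. In \S\ref{strat} and \S\ref{large}, $q$ is a power of a sufficiently large prime $p$, and $e(\cdot)$ is the standard additive character of $\F_q$. Varieties over $\Q$ are given fixed models over some $\Z[1/N]$. Bounds written with $\ll$ are uniform in $q$. The notation $c_q=o(q^\alpha)$ means that $c_{p^k}/p^{k\alpha}\to0$ as $k\to\infty$, for each sufficiently large $p$.

We need a variant of the Katz--Laumon stratification \cite{KL,FK,BKW} in which the bound on each stratum is attained. We derive it by Hooley's method of moments \cite{Hoo}.

A \emph{counting function} on a variety $T/\Q$ is a $\Z[q^{\pm1}]$-linear combination of functions $t\mapsto\#\mathcal Y_t(\F_q)$, where $\mathcal Y\to T$ is of finite type. Counting functions are stable under products, pullback and summation over fibres. They are trace functions of virtual $\ell$-adic sheaves, mixed of integer weights \cite[Thm.~3.3.1]{Del}. Deligne's theorem and Schur orthogonality give the following standard fact.
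\begin{enumerate}
\item[(W)] Consider a virtual lisse mixed sheaf on a smooth connected variety of dimension $m$ over $\F_q$. Let $2\omega$ be the largest weight that survives cancellation. Then its traces over $\F_{q^k}$ are at most the total rank times $q^{k\omega}$, and the sum of their squared moduli is not $o(q^{k(m+2\omega)})$ as $k\to\infty$.
\end{enumerate}

\begin{lem}\label{weights}
Let $\Phi$ be a counting function on an irreducible variety $T/\Q$. There is $\omega\in\frac12\Z\cup\{-\infty\}$ such that $\Phi\ll q^\omega$ on a dense open set. If $\omega$ is finite, then every dense open $T'\subset T$ has, in infinitely many characteristics, a point $t\in T'(\F_q)$ with $q^{-k\omega}\Phi_{q^k}(t)\not\to0$. Moreover $\sum_{T'(\F_q)}\Phi^2\ne o(q^{\dim T+2\omega})$.
\end{lem}
\begin{proof}
Shrink the model of $T$ until it is smooth and the graded pieces of the sheaves are lisse and pure. Let $2\omega$ be the largest weight whose part is a nonzero virtual representation of the fundamental group. By Chebotarev's theorem, this part has nonzero trace at a Zariski dense set of closed points of the model. These points have the stated property. The last assertion is (W) in their characteristics.
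\end{proof}

Now let $\Phi$ be a counting function on $T\times\A^1$, and let $\Gm$ act on $T$, possibly trivially. Define
\begin{gather*}
\sigma(t,\lambda)=\sum_{c\in\F_q}\Phi(t,c)e(-\lambda c),\qquad
\psi(t)=\frac1q\sum_{\lambda\ne0}|\sigma(t,\lambda)|^2,\\
A(t)^2=\E_{\mu\ne0}\max_{\lambda\ne0}|\sigma(\mu t,\lambda)|^2.
\end{gather*}
By Parseval's identity, $\psi$ is a counting function.

\begin{lem}\label{decay}
Each irreducible $\Gm$-stable subvariety $Z\subset T$ has a \emph{decay} $w\in\Z\cup\{\infty\}$ such that
\begin{enumerate}[(a)]
\item $A(t)^2\ll q^{-w}$ on a dense open subset of $Z$;
\item if $w<\infty$, then $\sum_{Z'(\F_q)}\psi\ne o(q^{\dim Z-w})$ for every stable dense open $Z'\subset Z$.
\end{enumerate}
\end{lem}
\begin{proof}
For large $p$, the sheaves underlying $\Phi(t,\cdot)$ are tame on $\A^1$, with bounded rank and a bounded number of singularities. Their Fourier transforms are therefore lisse on $\Gm$ and of bounded rank. By (W), for $t\in T(\F_q)$,
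\begin{equation}\label{pointwise}
\psi_{q^k}(t)=O_t(q^{k\alpha})\text{ for all }k\quad\Longrightarrow\quad\max_{\lambda\ne0}|\sigma(t,\lambda)|^2\ll q^{\lfloor\alpha\rfloor}.
\end{equation}

Apply Lemma \ref{weights} on $Z$ to $\varphi(t)=q^{-1}\sum_{\mu\ne0}\psi(\mu t)$, obtaining $\omega$ and an open set. Fix $t$ in that set. The function $\mu\mapsto\psi(\mu t)$ comes from a virtual sheaf that is lisse outside $O(1)$ points. It is nonnegative, with mean $O(q^{k\omega})$ over $\F_{q^k}$. So (W) shows that its weights are at most $2\omega$. Hence \eqref{pointwise} applies at $\mu t$ with $\alpha=\omega$, apart from $O(1)$ values of $\mu$. At those values it applies with $\alpha=\omega+1$, by positivity.

Thus $A(t)^2\ll q^{\lfloor\omega\rfloor}$. Since $\varphi\le A^2$, a finite $\omega$ must be an integer, and we take $w=-\omega$. Part (b) follows from the last assertion of Lemma \ref{weights}, as $0\le\varphi\ll q^\omega$ on the open set.
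\end{proof}

By noetherian induction, $T$ is a finite disjoint union of irreducible strata, on each of which (a) holds everywhere. At each step we are free to shrink the stratum. If $A$ is invariant under certain scalings of the coordinates, the strata may be chosen invariant too.

\section{Double and triple covers: large Fourier coefficients}\label{large}

Until the end of \S\ref{combine} we assume that $d\in\{2,3\}$ and $\rho(F)=n\ge2$. Recall that a polynomial of degree $2$ or $3$ with no root is irreducible. Define
\[K(x)=K_q(x)=\#\{y\in\F_q:F(y,x)=0\}-1.\]
Where $\Delta\ne0$, this is the trace function of a sheaf $\cF$ of rank $d-1$, which is lisse off $D$. Its geometric monodromy group is $\Z/2$, $S_3$ or $A_3$. Geometrically, $\cF$ is irreducible in the first two cases, and a sum of two dual characters in the third.

For a function $G$ on $\F_q^n$, put $\widehat G(u)=\E_xG(x)e(-u\cdot x)$. For a cone $V$, put
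\begin{equation}\label{proj}
\Pi_VG(x)=\sum_{0\ne u\in V(\F_q)}\widehat G(u)e(u\cdot x)=\sum_{[u]\in\PP V(\F_q)}\Big(\E_{x':\,u\cdot x'=u\cdot x}G(x')-\E G\Big).
\end{equation}
The second expression shows that $\Pi_V$ preserves counting functions when $V$ is defined over $\Q$.

\subsection{Modifying the weight}
\begin{lem}\label{modify}
We can write $K=K'+J$, where $K'$ and $J$ are counting functions, $\E J^2\ll q^{-1}$, and one of the following holds.
\begin{enumerate}[(I)]
\item $K'$ is a finite sum of functions $\Pi_VK$. Each $V$ is a $\Q$-irreducible cone whose closure is not linear, and $|\widehat K|^2\ll q^{-\dim V}$ on $V$.
\item $|\widehat{K'}(u)|^2\ll q^{-n}$ for all $u$.
\end{enumerate}
\end{lem}
\begin{proof}
Stratify $\A^n\setminus\{0\}$ into cones, using Lemma \ref{decay} with $\sigma(u,\lambda)=\widehat K(\lambda u)$. By Parseval's identity and (b), each stratum $V$ has decay $w\ge\dim V$. Call $V$ \emph{heavy} if equality holds, and let $K'$ be the sum of $\Pi_VK$ over the heavy strata. Since $\widehat K(0)\ll q^{-1/2}$ by the Lang--Weil bound, we have $\E J^2\ll q^{-1}$.

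Let $v\ne0$ be rational. By Lemma \ref{branch}, the cover is geometrically irreducible over a general line in direction $v$. The Lang--Weil bound gives
\[\sum_{u\cdot v=0}|\widehat K(u)|^2=\E_x|\E_tK(x+tv)|^2\ll q^{-1}.\]
So no heavy stratum lies in a rational hyperplane. Thus (I) holds if the open stratum is not heavy, while (II) holds if no other stratum is heavy.

To see that one of these occurs, let $\mathcal M$ be the intermediate extension of $\cF[n]$ to $\A^n$. Its trace function agrees with $\pm K$ up to $o(1)$ in mean square. The Fourier transform preserves purity and irreducibility of perverse sheaves, and is compatible with duality \cite{KL}. Hence the geometric constituents of the transform of $\mathcal M$ either all have full support, or all have proper support. The alternative does not depend on the large prime $p$. Indeed, by tameness and the Grothendieck--Ogg--Shafarevich formula, the generic rank of the transform is, up to sign, the difference between the Euler characteristics of $\mathcal M$ on $\A^n$ and on a general hyperplane.

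If the support is full, the sum of $|\widehat K|^2$ over any proper subvariety is $o(1)$, by the stalk estimates for intermediate extensions \cite[Ch.~1]{Kat}. Then only the open stratum can be heavy. If the support is proper, the sum off the support is $o(1)$. The part of the open stratum on the support also contributes $o(1)$, by (a). Then the open stratum is not heavy.
\end{proof}

\subsection{The differenced sums}
Put
\[a(h,u)=\E_xK(x)K(x+h)e(-u\cdot x),\]
and define $a'(h,u)$ in the same way from $K'$. Both are $O(1)$. We bound the mass of $a$ on three kinds of sets.

\begin{lem}[Lines]\label{lines}
There is a closed cone $\cE\ni0$ over $\Q$, of dimension at most $2$, such that for $h\notin\cE(\F_q)$ and $u\ne0$,
\[\sum_{\lambda\ne0}\big(|a(h,\lambda u)|^2+|a'(h,\lambda u)|^2\big)\ll q^{-1}.\]
\end{lem}
\begin{proof}
Work first over $\overline\Q$. By Lemma \ref{branch}, both $F(Y,x)$ and $F(Y,x+h)$ are irreducible over the geometric generic fibre of $x\mapsto u\cdot x$. Suppose that the fibre product of these two covers is reducible there. Since $d\le3$, the covers are then isomorphic. So every component $D_i$ of $D$ that is not a level set of $u\cdot x$ satisfies $D_i+h\subset D$. This confines $h$ to finitely many cosets of $\bigcap_i\Stab(D_i)$. That subspace has dimension at most $1$, because it meets $u^\perp$ inside $\Stab(D)=0$. Only finitely many sets of components arise as $u$ varies. So all such $h$ lie on a fixed finite union of affine lines, and hence in a cone $\cE$ as stated.

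For $h\notin\cE$, the two covers and their fibre product are geometrically irreducible over all but $O(1)$ hyperplanes $u\cdot x=c$. By constructibility the same holds in large characteristic. On these hyperplanes $K(x)K(x+h)$ has mean $O(q^{-1/2})$, by the Lang--Weil bound. Parseval's identity in $c$ gives the estimate for $a$.

Finally, substitute $K'=K-J$ in $a'$. The two cross terms have mean square $O(q^{-1})$ in $x$. The Fourier coefficients of $J(x)J(x+h)$ are $O(q^{-1})$. The estimate for $a'$ follows.
\end{proof}

The next proof uses the singular support $SS$ of Beilinson \cite{Bei}, extended to $\ell$-adic coefficients in \cite{Bar}. It commutes with smooth pullback and satisfies the usual bound under proper pushforward. The singular support of a complex contains that of each of its perverse constituents. Also, the extension by zero of a nonzero tame local system across a normal crossings divisor has the conormal bundles of all the strata in its singular support \cite{Sai}.

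\begin{lem}[Two-dimensional cones]\label{cones}
There is a closed cone $\Gamma$ over $\Q$, of dimension at most $2$, with the following property. Each geometrically irreducible closed cone $\mathcal C\subset\A^n_\Q$ of codimension at most $1$ has a dense open subset $\mathcal C'$ such that
\[\lim_{k\to\infty}\sum_{0\ne u\in V(\F_{q^k})}|a_{q^k}(h,u)|^2=0\]
whenever $h\in\mathcal C'(\F_q)$ and $V$ is a closed cone over $\F_q$, of dimension at most $2$, with no component inside $\Gamma$.
\end{lem}
\begin{proof}
Suppose the sum does not tend to zero. Put $G(x)=K(x)K(x+h)$, and let $\cF_h$ be the translate of $\cF$.

Let $f$ be the smooth map sending $([u],x)\in\PP^{n-1}\times\A^n$ to the affine hyperplane through $x$ with normal $u$. By \eqref{proj}, $\Pi_VG$ is a signed sum of trace functions of complexes $R\pr_{2*}f^*\mathcal N$, where $\mathcal N$ is supported on hyperplanes with normal in $V$. A covector pulled back by $f$ at $([u],x)$ restricts on $\A^n$ to a multiple of $u$. So these complexes have singular support in $\A^n\times V$.

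Now $\E(G\,\Pi_VG)=\E(\Pi_VG)^2$ is bounded and does not tend to zero. Since $G$ is bounded, a proper subvariety contributes $o(1)$ to the left side. On a dense open set $\Pi_VG$ has weights at most $0$, by (W). By orthogonality, some geometric constituent $\cG$ of $\cF\otimes\cF_h$ therefore occurs generically in one of the complexes. Hence
\begin{equation}\label{ss}
SS(j_{!*}\cG[n])\subset\A^n\times V,
\end{equation}
where $j$ is the inclusion of the complement of $D\cup(D-h)$.

Let $D_1$ be a component of $D$ not contained in $D-h$. An inertia generator $\gamma_1$ along $D_1$ acts nontrivially on $\cF$ and trivially on $\cF_h$. Let $N_1$ be its normal closure in the geometric monodromy group of $\cF\oplus\cF_h$. Then $N_1$ is $\Z/2$, $A_3$ or $S_3$. It is generated by the $N_1$-conjugates of $\gamma_1$, and it has no invariants in $\cF\otimes\cF_h$. Consequently $\gamma_1$ acts nontrivially on every nonzero $N_1$-stable subspace, and in particular on $\cG$.

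Suppose first that $D$ has a nonlinear component $D_1$. Then $\Stab(D_1)$ has codimension at least $2$, so $D_1\not\subset D-h$ for general $h\in\mathcal C$. By \eqref{ss}, $V$ contains the closed cone of normals to $D_1$. This cone is irreducible, of dimension at least $2$.

Otherwise all components of $D$ are hyperplanes, and their normals span $\A^n$. Choose components $D_1,D_2$ whose normals $u_1,u_2$ are independent and do not vanish identically on $\mathcal C$. (If $n=2$ the lemma is trivial, with $\Gamma=\A^2$.) If $u_1\cdot h$ and $u_2\cdot h$ avoid a finite set, then $D_1$ and $D_2-h$ are the only components of $D$ or $D-h$ containing $D_1\cap(D_2-h)$. Define $\gamma_1,N_1$ and $\gamma_2,N_2$ for these two divisors, at a general point of their intersection. The groups $N_1$ and $N_2$ commute, so the nonzero space $(\gamma_1-1)\cG$ is $N_2$-stable. Hence $\gamma_2$ acts nontrivially on it. Locally, $\cG$ thus has a tame summand of rank one that is ramified along both divisors. Its intermediate extension is its extension by zero. By \eqref{ss}, $V$ contains the plane spanned by $u_1$ and $u_2$.

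In both cases $V$ has a component in a fixed finite list of two-dimensional cones. Taking $\Gamma$ to be their union gives a contradiction.
\end{proof}

We say that $F$ is of \textbf{quadratic type} if $\cL_F$ is generated by an element algebraic over $\Q(Q)$, for a quadratic polynomial $Q\in\Z[\bX]$ whose quadratic part has rank at least $3$.

\begin{lem}\label{quadtype}
If $F$ is of quadratic type, then $N(F,B)\ll B^{n-1+\ep}$.
\end{lem}
\begin{proof}
Outside a hypersurface, each counted point $x$ has $Q(x)$ in a fixed thin subset of $\Z$. By Lemma \ref{count}(iv), $Q(x)$ takes $O(B^{1+\ep})$ values. Each value is taken $O(B^{n-2+\ep})$ times. To see this, complete three squares and fix all the new variables but $z_1,z_2$, leaving $c_1z_1^2+c_2z_2^2=m$. This has $O(B^\ep)$ solutions if $m\ne0$. It has $O(B)$ solutions in the $O(B^{n-3})$ cases where $m=0$.
\end{proof}

The next lemma plays the role of the symmetry argument in the inverse theorem for the $U^3$ norm \cite{GT}.

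\begin{lem}[Linear graphs]\label{graphs}
Suppose $n\ge36$ and $F$ is not of quadratic type. If $M$ is a rational $n\times n$ matrix of rank at least $n-1$, then $\sum_h|a(h,\lambda Mh)|^2\ll q^{n-3}$ for all $\lambda\ne0$.
\end{lem}
\begin{proof}
Put $Q(x)=\frac12x^TMx$, and let the skew matrix $M_-=\frac12(M-M^T)$ have rank $2\nu$. Put $g=Ke(-\lambda Q)$, so that
\[|a(h,\lambda Mh)|=|\E_x\,g(x+h)\overline{g(x)}e(-\lambda x^TM_-h)|.\]
Write $x=x_0+x_1$ and $h=h_0+h_1$, with the first parts in $\ker M_-$ and the second in a fixed complement. Expand $g(x)=\sum_\eta g_\eta(x_1)e(\eta\cdot x_0)$. The last average equals $\sum_\eta e(\eta\cdot h_0)\langle U_{h_1}g_\eta,g_\eta\rangle$, where $U_{h_1}f(x_1)=f(x_1+h_1)e(-\lambda x_1^TM_-h_1)$.

The operators $U_{h_1}$ have a nondegenerate commutator pairing. They therefore form a multiple of the Heisenberg representation of dimension $q^\nu$. Schur orthogonality gives $\sum_{h_1}|\langle U_{h_1}f,f\rangle|^2\le q^\nu\|f\|^4$. Parseval's identity in $h_0$ now yields
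\begin{equation}\label{heis}
\sum_h|a(h,\lambda Mh)|^2\le q^{n-\nu}\sum_Cm(C)^2,\qquad m(C)=\sum_{\xi\in C}|\sigma(\xi,\lambda)|^2.
\end{equation}
Here $C$ runs over the cosets of the $2\nu$-dimensional space $(\ker M_-)^\perp$, and
\[\sigma(\xi,\lambda)=\E_xK(x)e(-\lambda Q_\xi(x)),\qquad Q_\xi(x)=Q(x)+\xi\cdot x.\]
Since $\sum_Cm(C)\ll1$, we are done if $\nu\ge3$. Assume that $\nu\le2$, so that $Q$ has rank at least $n-5$.

Suppose $F$ had a root on the geometric generic fibre of $Q_\xi$, for some $\xi\in\overline\Q^n$. By Lemma \ref{branch}, $D$ would be a union of level sets of $Q_\xi$. These are irreducible and $D$ is defined over $\Q$, so $\xi$ would be rational. Then $F$ would be of quadratic type. Hence the cover is geometrically irreducible over all but $O(1)$ level sets of every $Q_\xi$. As in Lemma \ref{lines}, it follows that $\sum_{\lambda\ne0}|\sigma(\xi,\lambda)|^2\ll q^{-1}$.

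Stratify $\xi$-space by Lemma \ref{decay}, with the trivial action. Each stratum $\Xi$ has decay $w\ge2$ by the last estimate, and $\dim\Xi\le w$ by Parseval's identity. Suppose $w\le6$. The $O(q^7)$ functions $e(\lambda Q_\xi)$ with $\lambda\ne0$ and $\xi\in\Xi$ have mutual inner products of modulus at most $q^{-(n-5)/2}\le q^{-7}$. Bessel's inequality for almost orthogonal vectors gives $\sum_{\xi\in\Xi}\sum_{\lambda\ne0}|\sigma|^2\ll1$. By (b), $\dim\Xi\le w-1$.

Write $m=m_1+m_2$, where $m_1$ comes from the strata with $w\le6$. For each $\lambda\ne0$, part (a) gives $\sum_Cm_1(C)\ll q^{-1}$ and $m_2(C)\ll q^{4-7}$. Thus $\sum m_1^2\ll q^{-2}$ and $\sum m_2^2\ll q^{-3}$, which suffices in \eqref{heis} if $\nu\ge1$. If $\nu=0$ then each $C$ is a point, so $m_1(C)\ll q^{-2}$ and $\sum m_1^2\ll q^{-3}$.
\end{proof}

\subsection{Integral points on the strata}
Assume now that $n\ge36$, that $F$ is not of quadratic type, and that case (II) of Lemma \ref{modify} holds. Parseval's identity gives
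\begin{equation}\label{parseval}
\sum_u|a(h,u)|^2\ll1,\qquad\sum_h|a'(h,u)|^2\ll1,\qquad\sum_{h,u}|a(h,u)-a'(h,u)|^2\ll q^{n-1}.
\end{equation}
The first bound holds because $K$ is bounded. The second sum equals $q^n\sum_\xi|\widehat{K'}(\xi)\widehat{K'}(u-\xi)|^2$, so (II) applies. The third bound follows from $\E J^2\ll q^{-1}$.

Put $\Omega=(\A^n\setminus\cE)\times(\A^n\setminus\{0\})$, and let $\Gm$ scale $h$. Apply Lemma \ref{decay} to both $a(h,\lambda u)$ and $a'(h,\lambda u)$, and call the two majorants $A$ and $A'$. We obtain a partition of $\Omega$ into smooth irreducible strata $Z$, stable under scaling $h$ and $u$ separately. Each has decays $w$ and $w'$, with
\begin{equation}\label{major}
A\ll q^{-w/2},\qquad A'\ll q^{-w'/2}\qquad\text{on }Z(\F_q).
\end{equation}
We arrange that, for each of the projections $\pr_h$ and $\pr_u$ of $Z$, all nonempty fibres have the same dimension. Lemma \ref{lines}, the bounds \eqref{parseval} and property (b) give
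\begin{equation}\label{dims}
w,w'\ge2,\qquad\dim Z\le w+\dim\pr_hZ,\qquad\dim Z\le w'+\dim\pr_uZ.
\end{equation}
Let $N_Z(H)$ be the number of integer points of $Z$ of norm at most $H$. In particular $N_Z(H)\ll H^{n+\min(w,w')}$.

\begin{prop}\label{inverse}
If $w,w'\le3$, then
\[N_Z(H)\ll H^\ep\cdot\begin{cases}H^{n+2}&\text{if }w+w'=6,\\ H^n&\text{if }w+w'=5,\\ H^{n-3/7}&\text{if }w+w'=4.\end{cases}\]
\end{prop}
\begin{proof}
We may assume that $Z$ has a rational point. Being smooth, it is then geometrically irreducible. If its closure is linear, it is a product of two subspaces, and $\dim Z\le6$ by \eqref{dims}. Otherwise Lemma \ref{count}(ii) gives
\begin{equation}\label{dg}
N_Z(H)\ll H^{\dim Z-1+\ep}.
\end{equation}
Since $\dim Z\le n+3$, this settles the case $w+w'=6$.

We claim that $\dim Z\le n+1$ in the other cases. If $(w,w')=(3,2)$, then $\sum_Z|a'|^2\ll q^{\dim Z-3}+q^{n-1}$ by \eqref{parseval}, and the claim follows from (b).

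Next let $w=2$ and $\dim Z\ge n+1$. By \eqref{dims}, the closure $\mathcal C$ of $\pr_hZ$ has codimension at most $1$, and $\dim\pr_uZ\ge n-2$. So $Z'=\{(h,u)\in Z:u\notin\Gamma\}$ is dense in $Z$. The fibres $Z'_h$ have dimension at most $2$. By Lemma \ref{cones}, applied to their closures, the counting function $h\mapsto\sum_{u\in Z'_h}|a(h,u)|^2$ tends to zero under field extension at each point of $\mathcal C'$. This function is bounded, so Lemma \ref{weights} gives $\sum_{Z'}|a|^2=o(q^{\dim\mathcal C})$. By (b), $\dim Z\le\dim\mathcal C+1$. This proves the claim, and shows that $\mathcal C=\A^n$ when $\dim Z=n+1$.

By \eqref{dg}, it remains to treat the case $w=w'=2$ and $\dim Z=n+1$. Each fibre over $h$ then consists of $O(1)$ punctured lines, and the fibres over $u$ have dimension $f\in\{1,2\}$. Let $u_0$ be a primitive vector parallel to $u$, and put $U=H^{13/14}$. Since $\pr_uZ$ lies in a cone of dimension $n+1-f$, there are $O(HU^{n-f})$ vectors $u$ with $|u_0|\le U$. They contribute
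\[\ll H^{1+f}U^{n-f}\le H^3U^{n-2}\le H^{n-1}.\]
Among the other points, each $h$ occurs $O(H^{1/14})$ times. Since $1/2-1/14=3/7$, it suffices to show that $O(H^{n-1/2+\ep})$ vectors $h$ occur.

The image of $Z$ in $\PP^{n-1}\times\PP^{n-1}$ is generically finite over the first factor. If its degree is at least $2$, then $h$ lies in a thin set, and Lemma \ref{count}(iv) applies. Otherwise, for $h$ outside a hypersurface, $u$ is parallel to $(f_1(h),\ldots,f_n(h))$. Here the $f_i$ are integer forms of a common degree $\delta$ with no common factor. As $\dim\pr_uZ\ge n-1$, we have $\delta\ge1$. If $\delta=1$, Lemma \ref{graphs} bounds the sum of $|a|^2$ over a dense open subset of $Z$ by $O(q^{n-2})$. This contradicts (b), so $\delta\ge2$.

After linear changes of $h$ and $u$, we may assume that $f_1$ and $f_2$ are coprime and both contain $h_1^\delta$. Their resultant in $h_1$ is a nonzero polynomial in $h'=(h_2,\ldots,h_n)$, and its zeros account for $O(H^{n-1})$ vectors $h$. Fix any other $h'$. Then $g=\gcd(f_1(h),f_2(h))$ divides the resultant, so it has $O(H^\ep)$ possible values. The primitive vector $(f_1(h),f_2(h))/g$ is parallel to the nonzero vector $(u_1,u_2)$, so $f_1(h)/g\ll H$. Lemma \ref{count}(v), applied to the curve $gY=f_1(X,h')$, leaves $O(H^{1/2+\ep})$ choices for $h_1$.
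\end{proof}

\section{Application to the polynomial sieve}\label{sieve}

We write $\lesssim$ for $\ll$ up to a factor $B^{O(\ep)}$. Fix a smooth $W\ge0$, supported in $[-2,2]^n$, with $W\ge1$ on $[-1,1]^n$. Put
\[\langle G\rangle=B^{-n}\sum_{x\in\Z^n}W(x/B)G(x).\]
If $G$ has period $m$ and normalized Fourier coefficients $\widehat G$, Poisson summation gives
\begin{equation}\label{poisson}
\langle G\rangle=\sum_{u\in\Z^n}\widehat W(-Bu/m)\widehat G(u).
\end{equation}
The terms with $|u|>B^\ep m/B$ are negligible. If $G$ is a product of functions with coprime periods, then $\widehat G(u)$ is the product of their Fourier coefficients at unit multiples of $u$.

\subsection{The sieve inequality}
\begin{lem}\label{sievelem}
Let $P_1<\cdots<P_k$ be fixed positive powers of $B$. There are sets $\cP_i$, each of $\gg P_i/\log B$ primes in $[P_i,2P_i]$, such that
\[N(F,B)\lesssim B^n\langle T_1^2\cdots T_k^2\rangle+B^{n-1},\]
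where $T_i=\E_{p\in\cP_i}K_p$ for $i<k$, and $T_k=\E_{p\in\cP_k}K'_p$.
\end{lem}
\begin{proof}
By Lemma \ref{weights}, there is a nonzero $G\in\Z[\bX]$ such that $J_p(x)\ll p^{-1/2}$ whenever $p\nmid G(x)$. Discard the points with $\Delta(x)G(x)=0$. For the others, at most $C\ll1$ primes in our ranges divide $\Delta(x)G(x)$.

Take all the primes in each range, unless $d=3$ and $\Delta$ is an integer $m_0$ times a square. In that case take those with $(\frac{m_0}p)=1$. Divide the last set into $C+1$ nearly equal parts.

Let $x$ be a counted point and $p\nmid\Delta(x)$. Then $K_p(x)=1$ if $d=2$, and $K_p(x)=1+(\frac{\Delta(x)}p)$ if $d=3$. So the average of $K_p(x)$ over each of our sets is at least $1/3$, with one possible exception: the monodromy group is $S_3$, and the squarefree part of $\Delta(x)$ is one of the $O(B^\ep)$ integers $m$ in Lemma \ref{linnik}.

In that case $x$ is counted by the sextic
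\[F(Y+\sqrt{m\Delta},\bX)\,F(Y-\sqrt{m\Delta},\bX)\in\Z[Y,\bX].\]
Over $\overline\Q(\bX)$, a root of this sextic generates the splitting field of $F$. So the sextic is absolutely irreducible with branch divisor $D$, and its coefficients are $B^{O(1)}$. By Theorem \ref{high}, the exceptional points number $\lesssim B^{n-1}$.

Each remaining $x$ has a part of the last set containing no prime factor of $G(x)$. The average of $K'_p(x)$ over that part is at least $1/4$ for large $B$. Let $\cP_k$ be the part that serves the most points.
\end{proof}

\subsection{Case (I)}
Take $k=1$ and $P_1=B$. By Cauchy's inequality we may replace $K'$ by one function $G=\Pi_VK$. Put $m=\dim V$. The diagonal terms of $\E_{p,p'}\langle G_pG_{p'}\rangle$ contribute $\lesssim B^{-1}$. For $p\ne p'$, formula \eqref{poisson} gives, up to a negligible error,
\[\langle G_pG_{p'}\rangle\ll B^{-m}\#\{|u|\ll B^{1+\ep}:u\in V(\F_p),\ u\in V(\F_{p'})\}.\]
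By Lemma \ref{count}(ii), $\lesssim B^{m-1}$ vectors $u$ lie in $\overline V(\Q)$. By Lemma \ref{count}(iii), $\lesssim B^{m+1}$ other vectors occur, and each occurs for only $O(1)$ pairs $p,p'$. Averaging over $p,p'$ gives $\langle T_1^2\rangle\lesssim B^{-1}$. Thus $N(F,B)\lesssim B^{n-1}$ in case (I), for every $n\ge2$.

\subsection{Case (II): Poisson summation}
Assume (II) from now on. Let $s\ne s'$ be primes of size $S\ge B^{1/2}$, and let $G$ be bounded, with period $m$ coprime to $ss'$. Then for any $b\in\Z^n$,
\begin{equation}\label{pv}
\langle G(x)K'_s(x)K'_{s'}(x+b)\rangle\ll(m^{1/2}S/B)^n.
\end{equation}
Indeed, in \eqref{poisson} the primes $s,s'$ contribute a factor $O(S^{-n})$. Each class of $u$ modulo $m$ has total weight $O((S^2/B)^n)$, and $\sum_{u\bmod m}|\widehat G(u)|\ll m^{n/2}$.

Taking $k=1$ and $P_1=S=B^{n/(n+1)}$ in Lemma \ref{sievelem}, we get $\langle T_1^2\rangle\lesssim S^{-1}+(S/B)^n\ll S^{-1}$. This completes the proof of the second assertion of Theorem \ref{low}.

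For the first assertion, let $n\ge36$. By Lemma \ref{quadtype} we may assume that $F$ is not of quadratic type. Apply Lemma \ref{sievelem} with $(P_1,P_2,P_3)=(L,P,S)$, where
\[L=B^{3/54},\qquad P=B^{17/54},\qquad S=P^2,\qquad H=P/L=B^{14/54}.\]
These satisfy
\begin{equation}\label{params}
LPS=B,\qquad L^n\ge B^2,\qquad H^{3/7}=L^2.
\end{equation}
We must show that
\begin{equation}\label{goal}
\E\,\langle K_lK_{l'}K_pK_{p'}K'_{s_0}K'_s\rangle\lesssim B^{-1},
\end{equation}
where the average is over $l,l'\in\cP_1$, $p,p'\in\cP_2$ and $s_0,s\in\cP_3$.

Consider first the terms with $s=s_0$. Since $L^2P^2=B^{20/27}$, only $u=0$ matters when \eqref{poisson} is applied to the terms of $T_1^2T_2^2$. Hence $\langle T_1^2T_2^2\rangle\lesssim(LP)^{-1}$. As $(K'_s)^2\ll1+J_s^2$, these terms contribute $\lesssim S^{-1}((LP)^{-1}+S^{-1})\ll B^{-1}$.

The terms with $s\ne s_0$ and $p=p'$ are $O(P^{-n/2})$, by \eqref{pv} with $m=ll'p$. This is also acceptable.

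\subsection{Differencing}
Fix $l,l',s_0$ and $p\ne p'$. Put $r=ll's_0$, so that $r\asymp B/H$, and define
\[g=K_pK_{p'}\,\E_s\mathbf 1_{s\ne s_0}K'_s,\qquad\Sigma=\langle K_lK_{l'}K'_{s_0}\,g\rangle.\]
For \eqref{goal}, it suffices to prove that $\Sigma^2$ has average $\lesssim B^{-2}$.

The function $K_lK_{l'}K'_{s_0}$ has period $r$ and bounded mean square. Cauchy's inequality over the classes modulo $r$ gives
\[\Sigma^2\ll H^{-n}\sum_{|h|\ll H}\big|\langle g(x)g(x+rh)\rangle_h\big|.\]
Here $\langle\cdot\rangle_h$ is formed with the weight $W(t)W(t+rh/B)$, whose derivatives are uniformly bounded.

Expand the two averages, over $s$ and $s'$ say. By \eqref{pv} with $m=pp'$, each term with $s\ne s'$ is $O((PS/B)^n)=O(L^{-n})=O(B^{-2})$. The terms with $s=s'$ contribute $\lesssim S^{-1}\mathcal D$ to the average of $\Sigma^2$, where
\[\mathcal D=\E\,H^{-n}\sum_{|h|\ll H}\big|\langle(K_pK_{p'}K'_s)(x)\,(K_pK_{p'}K'_s)(x+rh)\rangle_h\big|.\]
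This average is restricted to $p\ne p'$ and $s\ne s_0$. It remains to prove that
\begin{equation}\label{last}
\mathcal D\lesssim SB^{-2}=P^{-4}L^{-2}.
\end{equation}

\section{Combining the estimates}\label{combine}

Each bracket in $\mathcal D$ is $O(1)$, since $s\le B$ and $K'_s$ has bounded mean square. By Lemma \ref{count}(i), the vectors $h$ lying in $\cE$ modulo $p$, $p'$ or $s$ contribute $O(H^{2-n})$. For the other $h$, formula \eqref{poisson} bounds the bracket, up to a negligible error, by a constant times
\[\sum_{|u|\ll HB^\ep}|a_p(rh,\overline{p's}\,u)|\,|a_{p'}(rh,\overline{ps}\,u)|\,|a'_s(rh,\overline{pp'}\,u)|.\]
The terms with $u=0$ contribute $O(H^{-n/2})$ to $\mathcal D$, by Cauchy's inequality and the second bound in \eqref{parseval}. Both of these contributions are admissible in \eqref{last}.

In the remaining terms, $z=(h,u)$ lies in $\Omega$ over $\Q$ and modulo each of $p,p',s$. We set the majorants $A_t(z)$ and $A'_t(z)$ equal to zero when $z$ is not in $\Omega$ modulo the prime $t$.

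Now average over $s_0$. Since $s\asymp pp'\asymp S$, the integer $r=ll's_0$ takes each invertible value modulo $s$, and each invertible value modulo $pp'$, at most $O(1)$ times. By Cauchy's inequality, the average of the summand over $s_0$ is $\lesssim A_p(z)A_{p'}(z)A'_s(z)$. Hence \eqref{last} follows from
\begin{equation}\label{final}
\sum_{|z|\ll HB^\ep}\alpha(z)\beta(z)^2\lesssim H^nP^{-4}L^{-2},\qquad\alpha=\E_{s\in\cP_3}A'_s,\quad\beta=\E_{p\in\cP_2}A_p.
\end{equation}

Let $z$ lie over $\Q$ in the stratum $Z$, with decays $w$ and $w'$. Call a prime in $\cP_2\cup\cP_3$ \emph{bad} for $z$ if the reduction of $z$ is not in $Z$. Each $z$ has $O(1)$ bad primes. All decays are at least $2$, so \eqref{major} gives
\[\beta(z)^2\lesssim P^{-\min(w,4)},\qquad\alpha(z)\ll P^{-w'}+\alpha_1(z),\qquad\alpha_1(z)\lesssim S^{-2}=P^{-4},\]
where $\alpha_1$ is the contribution of the bad primes $s$.

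\subsection{The local contribution}
For each stratum $\tilde Z$, with second decay $\tilde w'$, Lemma \ref{count}(iii) shows that $\lesssim H^{n+\tilde w'+1}$ points $z$ reduce into $\tilde Z$ modulo some $s\in\cP_3$. Therefore
\[\sum_z\alpha_1(z)\lesssim S^{-1}\sum_{\tilde Z}H^{n+1}(H/P)^{\tilde w'}\ll H^nP^{-1}L^{-3}.\]
So the points with $w\ge3$ contribute $\lesssim H^nP^{-4}L^{-3}$ to $\sum\alpha_1\beta^2$. There are $\lesssim H^{n+2}$ points with $w=2$, and they contribute $\lesssim H^{n+2}P^{-6}=H^nP^{-4}L^{-2}$. Both bounds agree with \eqref{final}.

\subsection{The global contribution}
It remains to check, for every stratum with $w'<\infty$, that
\begin{equation}\label{need}
N_Z(HB^\ep)\lesssim H^nL^{-2}P^{w'+\min(w,4)-4}.
\end{equation}
Note that $H^j\le L^{-2}P^j$ for $j\ge2$. So \eqref{need} follows from $\dim Z\le n+w'$ if $w\ge4$. It follows from $\dim Z\le n+w$ if $w\le3$ and $w'\ge4$.

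If $w,w'\le3$, then by \eqref{params} the right side of \eqref{need} equals
\[H^{n+2},\qquad H^{n+1}/L,\qquad H^{n-3/7}\]
for $w+w'=6,5,4$ respectively. Since $H\ge L$, Proposition \ref{inverse} gives \eqref{need} in all three cases.

This proves \eqref{final}, and with it \eqref{last} and \eqref{goal}. By Lemma \ref{sievelem}, $N(F,B)\lesssim B^{n-1}$. The proof of Theorem \ref{low} is complete, and Theorem \ref{main} follows. \qed

\section{Examples}\label{examples}

\begin{example}[Cyclic covers]\label{excyc}
Let $f$ be as in Theorem \ref{cyclic}. Then $Y^d-f$ is absolutely irreducible by Eisenstein's criterion, and $D=\{f=0\}$. A translation preserving $D$ multiplies $f$ by a constant, and comparing leading forms shows that the constant is $1$. By hypothesis, therefore, $\Stab(D)=0$. So $\rho(F)=n$ by Lemma \ref{branch}, and Theorem \ref{cyclic} follows from Theorem \ref{main}.
\end{example}

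\begin{example}[The exponent is sharp]
For any $n,d\ge2$, the polynomial $F=Y^d-X_1\cdots X_n-1$ has rank $n$, by Example \ref{excyc}. The hyperplane $x_1=0$ gives $N(F,B)\gg B^{n-1}$.
\end{example}

\begin{example}[A logarithm can occur]
The polynomial $F=Y^d+X_1Y+X_2$ has rank $2$, since its branch curve is not a union of lines. Each integer $y$ with $1\le y\le B^{1/d}/2$ is a root at $\gg B/y$ points of the box, and each point has at most $d$ roots. Hence $N(F,B)\gg B\log B$. So the bound $O(B^{n-1})$, proved in \cite{BCSSV} for $d\ge5$ and an absolutely irreducible top part, fails in the generality of Theorem \ref{high}.
\end{example}

\begin{thebibliography}{99}
\bibitem{Bar} O. Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.
\bibitem{Bei} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).
\bibitem{Bha} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.
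\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem{BKW} D. Bonolis, E. Kowalski and K. Woo, \emph{Stratification theorems for exponential sums in families}, arXiv:2506.18299.
\bibitem{BPW} D. Bonolis, L. B. Pierce and K. Woo, \emph{Counting integral points in thin sets of type II: singularities, sieves, and stratification}, arXiv:2505.11226.
\bibitem{survey} D. Bonolis, L. B. Pierce and K. Woo, \emph{Counting points in thin sets: a survey}, arXiv:2603.23334.
\bibitem{BSW} D. Bonolis, T. Santens and K. Woo, \emph{Integral points on thin sets of type II: a Galois-group-dependent polynomial sieve}, arXiv:2612.18231.
\bibitem{Bro} N. Broberg, \emph{Rational points on finite covers of $\PP^1$ and $\PP^2$}, J. Number Theory 101 (2003).
\bibitem{BCSSV} T. Buggenhout, R. Cluckers, P. Salberger, T. Santens and F. Vermeulen, \emph{Serre's question on thin sets in projective space}, arXiv:2506.13471.
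\bibitem{Coh} S. D. Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. 43 (1981).
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{FK} \'E. Fouvry and N. Katz, \emph{A general stratification theorem for exponential sums, and applications}, J. Reine Angew. Math. 540 (2001).
\bibitem{GT} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).
\bibitem{HB84} D. R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. 266 (1984).
\bibitem{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem{HBP} D. R. Heath-Brown and L. B. Pierce, \emph{Counting rational points on smooth cyclic covers}, J. Number Theory 132 (2012).
\bibitem{Hoo} C. Hooley, \emph{On exponential sums and certain of their applications}, Journ\'ees Arithm\'etiques 1980, Cambridge Univ. Press, 1982.
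\bibitem{Kat} N. Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies 159, Princeton Univ. Press, 2005.
\bibitem{KL} N. Katz and G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).
\bibitem{Sai} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).
\bibitem{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).
\bibitem{Ser} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.
\bibitem{Ver} F. Vermeulen, \emph{Dimension growth for affine varieties}, Int. Math. Res. Not. (2024).
\end{thebibliography}
\end{document}
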